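\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\fA}{\mathfrak{A}}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title[The equation $X^n-1=BZ^n$]{On the equation $X^n-1=BZ^n$ and the diagonal Nagell--Ljunggren equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the diagonal Nagell--Ljunggren equation $\frac{X^p-1}{X-1}=p^{\epsilon}Y^p$, $\epsilon\in\{0,1\}$, has no integer solution with $|X|\ge2$ for any prime $p\ge5$. As a consequence, if $n\ge3$ has a prime factor that does not divide $\varphi(\rad B)$, then the only solutions of $X^n-1=BZ^n$ with $B,|Z|>1$ are $18^3-1=17\cdot7^3$ and $(-19)^3-1=20\cdot(-7)^3$. This settles a conjecture of Bartolom\'e and Mih\u{a}ilescu.
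\end{abstract}

\maketitle

\section{Introduction}

Let $B>1$ and $n\ge3$ be integers and put $\varphi^*(B)=\varphi(\rad B)$. We study the binary Thue equation
\begin{equation}\label{bin}
X^n-1=BZ^n,
\end{equation}
and call a solution trivial if $|Z|\le1$. Bennett \cite{Be} showed that for fixed $B$ and $n$ there is at most one solution in positive integers. Bartolom\'e and Mih\u{a}ilescu \cite[Conjecture 1.1]{BM} conjectured that $(X,Z;B,n)=(18,7;17,3)$ is the only nontrivial solution with $(n,\varphi^*(B))=1$. For a prime exponent $n=p$, this hypothesis leads to the diagonal Nagell--Ljunggren equation
\begin{equation}\label{dn}
\frac{X^p-1}{X-1}=p^{\epsilon}Y^p,\qquad |X|\ge2,\quad \epsilon\in\{0,1\}.
\end{equation}

Mih\u{a}ilescu \cite{Mi2} obtained upper bounds of the shape $\log|X|\ll p\log p$ for \eqref{dn}. He also showed that a solution with $p\ge5$ requires that Vandiver's conjecture fail for $p$, or that the index of irregularity $i(p)$ be at least $\sqrt p-1$. The main theorem of \cite{BM} builds on this. It states that a further solution of \eqref{bin} with prime exponent $p\nmid\varphi^*(B)$ must have $p>163\cdot10^6$, $X-1=\pm B/p^{\epsilon}$ and $B<p^p$. These conditions leave infinitely many exponents undecided, and Bennett and Levin \cite{BL} record that even the finiteness of the set of solutions in the diagonal case is open. (The preprint \cite{Mi3} proposes a nonexistence statement for the homogeneous equation $(x^p+y^p)/(x+y)=p^\epsilon z^q$. We know of no confirmation of it and use nothing from it.)

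We solve both problems completely.

\begin{theorem}\label{tbin}
Let $B>1$ and $n\ge3$, and suppose that some prime factor of $n$ does not divide $\varphi^*(B)$. Then the only nontrivial solutions of \eqref{bin} are
\[ (X,Z;B,n)=(18,7;17,3)\quad\text{and}\quad(-19,-7;20,3). \]
\end{theorem}

Thus the conjecture of \cite{BM} is true once the second solution is added to it. The restriction $n\ge3$ is needed because of the Pell equation $X^2-1=2Z^2$. Theorem \ref{tbin} follows from

\begin{theorem}\label{tdn}
Equation \eqref{dn} has no solution in integers for any prime $p\ge5$.
\end{theorem}

Besides textbook algebraic number theory, we use three published results. As usual, $h^+h^-$ is the class number of the $p$-th cyclotomic field, and $A$ is the $p$-part of its class group.
\begin{itemize}
\item[(I)] For $p<2^{31}$ one has $p\nmid h^+$, $|A|=p^{i(p)}$ and $i(p)\le9$ \cite{HHO}. Moreover $i(p)=0$ for $p<37$ and $i(p)\le1$ for $p<157$ \cite{Wa}.
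\item[(II)] No prime $p<10^{12}$ satisfies $2^{p-1}\equiv3^{p-1}\equiv1\bmod p^2$ \cite{DK}.
\item[(III)] For $p=3$, equation \eqref{dn} implies $X\in\{18,-19,-2\}$ (Nagell and Ljunggren, see \cite{Ri}). For the regular primes $p=5,7,11,13$ it has no solution (\cite[Theorem 4]{Mi2}; see also \cite{BHM}).
\end{itemize}

\begin{remark}\rm
The main step is the bound $\log|X|\ll\sqrt p\,\log^3p$. Like the bounds in \cite{BHM,Mi1,Mi2,BM}, it comes from Runge's method in the cyclotomic field. There, an algebraic number agrees with a binomial series only up to an unknown root of unity, which varies with the embedding. We remove this root of unity at a proportion $2/\log p$ of all embeddings at once.

In the other direction, $\log|X|\gg p$ follows from linear forms in two logarithms \cite{La,Mg}. Together the two bounds leave finitely many $p$. To reach the range of (I) we need good constants. We obtain them from an estimate for $h^+$ and from a variant of Laurent's interpolation determinant.
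\end{remark}

Section 2 relates \eqref{bin} to \eqref{dn} and collects lemmata on class groups and power series. Theorem \ref{tdn} is proved in Section 3 and Theorem \ref{tbin} in Section 4. Two technical proofs are deferred to the Appendix.

\section{Preliminary results}

\subsection{Link between the two equations}\label{link}
Let $p$ be an odd prime, $|X|\ge2$ and $F=(X^p-1)/(X-1)>0$. We have $p\mid F$ exactly when $X\equiv1\bmod p$, and $p^2\nmid F$. Modulo any other prime $q\mid F$ the order of $X$ is $p$, so $q\equiv1\bmod p$ and $q\nmid X-1$. If $X^p-1=BZ^p$ and $p\nmid\varphi^*(B)$, then $q\nmid B$, so the exponent of $q$ in $F$ is a multiple of $p$. Hence $X$ gives a solution of \eqref{dn}, as observed in \cite{BM}.

\subsection{Notation}
By (III), we may assume until the end of Section 3 that $(X,Y)$ solves \eqref{dn} with $p\ge17$. Put $H=|X|$ and $d=(p-1)/2$. Since $p<F<2H^{p-1}$ and the prime factors of $Y$ are $\equiv1\bmod 2p$, we have
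\[ 2p<Y<H. \]
Let $\zeta=\exp(2\pi i/p)$, $\K=\Q(\zeta)$ and $\lambda=1-\zeta$. Let $G$ be the Galois group of $\K$, with elements $\sigma_c:\zeta\mapsto\zeta^c$. The conjugates of $\alpha=(X-\zeta)/\lambda^{\epsilon}$ are integral, prime to $p$ and pairwise coprime, and their product is $Y^p$. Thus $(\alpha)=\fA^p$ for an ideal $\fA$ of norm $Y$.

We speak of the \emph{first case} if $p\nmid X(X^2-1)$. Otherwise we are in the \emph{second case}, and $X\equiv X_0\bmod p$ with $X_0\in\{0,1,-1\}$.

\subsection{Furtw\"angler's congruences}
The following argument is classical; compare \cite[Theorem 2]{Mi2}.

\begin{lemma}\label{furt}
In the first case, $2^{p-1}\equiv3^{p-1}\equiv1\bmod p^2$. In the second case, $X\equiv X_0\bmod p^2$.
\end{lemma}

\begin{proof}
Let $r\ne p$ be a prime dividing $X(X^2-1)$; it does not divide $Y$. The $p$-th power residue symbol $(\cdot/r)$ is trivial on real numbers prime to $r$, and $(\zeta/r)=1$ if and only if $r^{p-1}\equiv1\bmod p^2$. Take $c\equiv1/(X-1)\bmod p$ if $\epsilon=0$, and $c=0$ if $\epsilon=1$. Then $\beta=\zeta^c\alpha$ is congruent to a rational integer modulo $\lambda^2$, and Eisenstein reciprocity gives $(\beta/r)=(r/\fA)^p=1$. Modulo $r$ we find the following.
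\begin{itemize}
\item If $\epsilon=0$ and $r\mid X$, then $\beta\equiv-\zeta^{c+1}$, where $c+1\equiv cX\bmod p$.
\item If $\epsilon=0$ and $r\mid X\mp1$, then $\beta^2\equiv\zeta^{2c+1}(\zeta+\bar\zeta\mp2)$, where $2c+1\equiv c(X+1)\bmod p$.
\item If $\epsilon=1$ and $r\mid X$, then $\beta^2(\zeta+\bar\zeta-2)\equiv\zeta$.
\end{itemize}
So $r^{p-1}\equiv1\bmod p^2$ holds for all $r\mid X$ if $p\nmid X$, and for all $r\mid X^2-1$ if $p\nmid X^2-1$. The first claim follows since $6\mid X(X^2-1)$. In the second case we get $(X+1)^{p-1}\equiv1\bmod p^2$ if $X_0=0$, and $X^{p-1}\equiv1\bmod p^2$ if $X_0=\pm1$. This gives the second claim.
\end{proof}

\subsection{Auxiliary facts on the class group}
Let $V$ be the subgroup of $\K^\times/\K^{\times p}$ generated by
\[ u_c=\frac{X-\zeta^c}{X-\zeta^{-c}},\qquad 1\le c\le d. \]
In the second case put $\alpha_0=(X-\zeta)/(X_0-\zeta)$. Let $V_0$ and $V_0^-$ be the subgroups generated by the conjugates of $\alpha_0$ and of $\alpha_0/\bar\alpha_0$, respectively.

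\begin{lemma}\label{kummer}
We have $|V|\le ph^-$. In the second case, $|V_0|\le|A|$, the order of $V_0^-$ divides $h^+$, and $|V|\le p|V_0^-|$.
\end{lemma}

\begin{proof}
Sending $u=\prod u_c^{m_c}$ to the class of the ideal $(u)^{1/p}$ defines a homomorphism $V\to A^-$. If $u$ is in the kernel, it is a unit times a $p$-th power. Then $u^2=u/\bar u$ is a root of unity times a $p$-th power. So the kernel has order at most $p$.

In the second case, $(\alpha_0)=\fA^p$, and Lemma \ref{furt} gives $\alpha_0\equiv1\bmod\lambda^{2p-3}$. So $\alpha_0$ is a $p$-th power in $\Q_p(\zeta)$, and $\K(V_0^{1/p})/\K$ is unramified. By class field theory, $|V_0|\le|A|$. Complex conjugation inverts both $V_0^-$ and $\mu_p$, so it acts trivially on the Galois group $\operatorname{Hom}(V_0^-,\mu_p)$. This group is therefore a quotient of $A^+$. Finally, $u_1$ and $\alpha_0/\bar\alpha_0$ differ by a root of unity.
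\end{proof}

\begin{lemma}\label{class}
If $p>2^{31}$, then $ph^-\le(\sqrt p/4)^d$ and $ph^+\le(\sqrt p/15)^d$.
\end{lemma}

The proof is in the Appendix.

\subsection{Binomial series}
For $\theta=\sum_{c=1}^{p-1}n_c\sigma_c\in\Z[G]$ let
\[ f_\theta(T)=\prod_c(1-\zeta^cT)^{n_c/p}=\sum_{j\ge0}a_j(\theta)T^j\in\K[[T]]. \]
Then $f_{\theta+\theta'}=f_\theta f_{\theta'}$ and $\sigma a_j(\theta)=a_j(\sigma\theta)$. For $j<p$ the numbers $p^j\binom{n_c/p}{j}$ are integers, so $p^ja_j(\theta)\in\Z[\zeta]$. If $\sum|n_c|\le kp$, then $f_\theta$ is dominated coefficientwise by $(1-T)^{-k}$.

The next lemma extends the Vandermonde argument of \cite[Lemma 2.10]{BM}, which treats the conjugates of a single $\theta$.

\begin{lemma}\label{regular}
Let $N\le p$, and let $\theta_1,\dots,\theta_N\in\Z[G]$ be pairwise incongruent modulo $p$. Then the matrix $(a_j(\theta_i))_{0\le j<N,\,1\le i\le N}$ is regular.
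\end{lemma}

\begin{proof}
Put $\rho(\theta)=\sum n_c\zeta^c$. Then $\lambda^{p-1}\mid\rho(\theta)$ only if $\theta\equiv0\bmod p$. Let $\mathcal O$ be the localization of $\Z[\zeta]$ at $\lambda$. We compute with series in $U$ modulo $U^p$. If $0\le v\le p-1$ and $\lambda^v\mid\rho(\theta)$, the series
\[ F_{\theta,v}(U):=f_\theta(p\lambda^{-v}U)=\exp\Big(-\sum_{j=1}^{p-1}\frac{\sigma_j\rho(\theta)}{\lambda^v}\Big(\frac p{\lambda^v}\Big)^{j-1}\frac{U^j}j\Big) \]
has coefficients in $\mathcal O$. For $v<p-1$ it is congruent to $\exp(-\rho(\theta)\lambda^{-v}U)$ modulo $\lambda$.

We prove the following by descending induction on $v$. \emph{If $\Theta$ consists of $s\le p$ pairwise incongruent elements with $\lambda^v\mid\rho(\theta)$, then the $\K$-span of the $F_{\theta,v}$, $\theta\in\Theta$, contains series $g_j=U^j+O(U^{j+1})$, $0\le j<s$, with coefficients in $\mathcal O$.} The case $v=0$ implies the lemma.

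For $v=p-1$ we have $s\le1$, and the claim is clear. For $v<p-1$, split $\Theta$ into classes $\Theta_r$ according to the residue $r\in\mathbb F_p$ of $-\rho(\theta)\lambda^{-v}$. Pick $\theta_r$ in each nonempty class. The claim for $\Theta_r-\theta_r$ and $v+1$ provides series $g_{r,j}$, $j<|\Theta_r|$. The $s$ series
\[ \lambda^{-j}g_{r,j}(\lambda U)\,F_{\theta_r,v}(U) \]
lie in our span, have coefficients in $\mathcal O$, and reduce to $U^j\exp(rU)$ modulo $\lambda$. The coefficient of $U^m$ in this reduction is $\frac1{m!}(\partial/\partial r)^jr^m$. So, up to nonzero factors, the coefficients with $m<s$ form a confluent Vandermonde matrix, which is invertible over $\mathbb F_p$. Row reduction over $\mathcal O$ now yields the $g_j$.
\end{proof}

\subsection{An approximation lemma}
We need an explicit form of a result of Newman \cite{Ne}. Its proof is also in the Appendix.

\begin{lemma}\label{approx}
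Let $\tau>0$, $\delta_0=9^\tau$ and $\delta_k=9^\tau\big(\frac{e\tau}{8k}\big)^{2k}$ for $k\ge1$. For each $k\ge0$ there is a quotient $r_k$ of two real polynomials of degree at most $k$, whose denominator has no zero in $[-\tau,\tau]$, such that $|e^z-r_k(z)|\le\delta_ke^z$ on $[-\tau,\tau]$.
\end{lemma}

\section{Proof of Theorem \ref{tdn}}

\subsection{An upper bound for the solutions}

\begin{proposition}\label{upper}
Let $1\le k<p$, $1\le g\le d$ and $2\le N\le p$ be integers with $(k+1)^d>(N-1)\,|V|\,p^{g-1}$. Then
\[ \Big(\frac{g(N-1)}d-\frac k2\Big)\log H\le\binom N2\log(2p)+N\log(2^kN). \]
\end{proposition}

\begin{proof}
Identify $(m_c)\in\Z^d$ with $\theta=\sum_{c=1}^dm_c(\sigma_c-\sigma_{-c})$, and put $\gamma(\theta)=f_\theta(1/X)\in\mathbb C$. Then $\gamma(\theta)^p=\prod u_c^{m_c}$, so the $\theta$ with $\gamma(\theta)\in\K$ form a subgroup $L$ of index $|V|$ in $\Z^d$. For $\theta\in L$ we have $(\gamma(\theta))=\fA^\theta$, and all conjugates of $\gamma(\theta)$ have modulus $1$. The maps
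\[ \chi_c:L\to\mu_p,\qquad\chi_c(\theta)=\sigma_c\gamma(\theta)/f_{\sigma_c\theta}(1/X), \]
are homomorphisms, with $\chi_1=1$ and $\chi_{-c}=\bar\chi_c$. Hence the common kernel $L'$ of $\chi_{\pm1},\dots,\chi_{\pm g}$ has index at most $|V|p^{g-1}$ in $\Z^d$.

By hypothesis, some coset of $L'$ contains $N$ points of $\{0,\dots,k\}^d$. Subtracting one of them, say $(b_c)$, from all of them gives $\theta_1,\dots,\theta_N\in L'$. These are pairwise incongruent modulo $p$. The numbers $\gamma(\theta_i)$ have the common denominator
\[ \mathfrak D=\prod_{c=1}^d\sigma_c\fA^{b_c}\,\sigma_{-c}\fA^{k-b_c},\qquad\text{of norm }Y^{dk}. \]

Consider the rows $\mathbf a_j=(a_j(\theta_i))_i$ and $\boldsymbol\gamma=(\gamma(\theta_i))_i$. By Lemma \ref{regular}, $\mathbf a_0,\dots,\mathbf a_{N-1}$ is a basis of $\K^N$. Let $m$ be the least index for which $\boldsymbol\gamma$ lies in the span of $\mathbf a_0,\dots,\mathbf a_m$. Then
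\[ \Delta=\det(\mathbf a_0,\dots,\mathbf a_{m-1},\boldsymbol\gamma,\mathbf a_{m+1},\dots,\mathbf a_{N-1})\ne0,\qquad p^{\binom N2}\Delta\in\mathfrak D^{-1}. \]
The entries of $\sigma\mathbf a_j$ are bounded by $\binom{k+j-1}j\le2^{k+j-1}$. Hadamard's inequality gives
\[ |\sigma\Delta|\le D:=2^{\binom N2}(2^kN)^N\qquad\text{for all }\sigma\in G. \]

Now let $\sigma$ be one of $\sigma_{\pm1},\dots,\sigma_{\pm g}$. The tail $\mathbf t_l=\sum_{j\ge l}X^{-j}\sigma\mathbf a_j$ has entries bounded by $2^{k+l}H^{-l}$, and $\sigma\boldsymbol\gamma=\mathbf t_0$ by the choice of $L'$. In $\sigma\Delta$ we may therefore replace the row $\sigma\boldsymbol\gamma$ by $\mathbf t_m$.

If $m<N-1$, a second row can be made small. The first $m+1$ rows span the same space as $\sigma\mathbf a_0,\dots,\sigma\mathbf a_m$. This space contains $\mathbf t_0$, hence also
\[ X^{m+1}\mathbf t_{m+1}=\sigma\mathbf a_{m+1}+\sum_{m+1<j<N}X^{m+1-j}\sigma\mathbf a_j+X^{m+1}\mathbf t_N. \]
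So we may replace the row $\sigma\mathbf a_{m+1}$ by $-X^{m+1}\mathbf t_N$. Whatever the value of $m$, we obtain
\[ |\sigma\Delta|\le N^{N/2}\,2^{Nk+\binom N2+1}H^{1-N}\le DH^{1-N}. \]
Taking the norm gives
\[ 1\le Y^{dk}\big(p^{\binom N2}D\big)^{2d}H^{-2g(N-1)}, \]
and the claim follows from $Y<H$.
\end{proof}

\begin{corollary}\label{cupper}
Let $p>2^{31}$. Put $c=4$ in the first case and $c=15$ in the second case. Then $\log H\le\frac2c\sqrt p\,\log^3p$.
\end{corollary}

\begin{proof}
By Lemmata \ref{kummer} and \ref{class}, $|V|\le(\sqrt p/c)^d$. Take
\[ k=\lceil e^2\sqrt p/c\rceil,\qquad g=\lceil2d/\log p\rceil,\qquad\eta=g/d,\qquad N=\lceil k/\eta\rceil+1. \]
Then $k+1\le7.4\sqrt p/c$, $\ 2/\log p\le\eta<0.1$ and $10^5<N<p$. We have $|V|p^{g-1}\le k^d$ and $(1+1/k)^d\ge2^{d/k}>p$, so Proposition \ref{upper} applies. As $k\le\eta(N-1)$, it gives
\[ \eta\log H\le N\Big(\log(2p)+2\eta\log2+\frac{2\log N}{N-1}\Big)\le N(\log p+1)\le1.05\,N\log p. \]
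It remains to use $N/\eta\le(k+1)/\eta^2\le\frac{1.85}c\sqrt p\,\log^2p$.
\end{proof}

\subsection{A lower bound for the solutions}

\begin{proposition}\label{lower}
If $p>2^{31}$, then $\log H>p/31$.
\end{proposition}

\begin{proof}
Suppose that $\ell=\log H\le p/31$. Note that $\ell>22$, since $H>2p$. Put $B_0=p^\epsilon|X-1|$ and $\xi=H/Y=e^t$. Equation \eqref{dn} reads $B_0=e^{pt}(1-X^{-p})$, so $0<t\le(\ell+\log4p)/p$.

Let $a=\lceil5\ell/8\rceil$, and let $I$ be the largest multiple of $6$ not exceeding $5p\ell/(12a)$. Set
\[ \nu=I/p,\qquad M=Ia/2,\qquad\tau=M/20. \]
We have $\frac23(1-\frac1a)-\frac6p\le\nu\le\frac23$. So $\nu>0.6$ always, and $\nu>0.65$ if $\ell\ge100$. Whether $\ell<100$ or not, it follows that $t\le\nu/20$. Thus
\begin{equation}\label{par}
tpa\le2\tau,\qquad M>2^{31},\qquad4.8M\le p\ell\le4.8M(1+10/p).
\end{equation}
For $0\le i\le I$ and $0\le j<a$ put $s=i+pj$ and $w_s=\xi^iB_0^j$. The integers $s$ are distinct and lie in $[0,pa]$, and
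\begin{equation}\label{ws}
|w_se^{-ts}-1|\le2aH^{-p}\le e^{-4.79M}.
\end{equation}

\emph{The determinant.} Consider the matrix with columns indexed by these $s$ and with the $2M$ rows $\big(\binom sk\big)_s$ and $\big(\binom skw_s\big)_s$, $0\le k<M$. We claim that it has rank $2M$. Suppose that $P(s)=w_sQ(s)$ for all $s$, with polynomials $P,Q$ of degree less than $M$. Then
\[ P(s+1)Q(s)=\xi P(s)Q(s+1) \]
holds at the $2M$ points with $i<I$, hence identically. As $\xi\ne1$, comparing leading coefficients shows that $PQ=0$. Then $P=Q=0$, which proves the claim.

Select $2M$ columns with determinant $\Delta\ne0$. By Laplace expansion, $\Delta$ is an integral combination of powers $\xi^S$, where $S$ is the sum of the $i$ over $M$ columns. Each value of $i$ occurs at most $a$ times, so the exponents $S$ lie in an interval of length $M(I/2+1)$. Hence $|\Delta|\ge Y^{-M(I/2+1)}$, and by \eqref{par}
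\begin{equation}\label{dlow}
\log|\Delta|\ge-(2.4\nu+10^{-6})M^2.
\end{equation}

Let $\mathcal P\subset\R^{2M}$ be the space of polynomials of degree less than $M$, evaluated at the selected $s$. Let $\Omega$ be the volume spanned in $\mathcal P$ by the first $M$ rows. Let $T:\mathcal P\to\mathcal P^\perp$ be multiplication by $(w_s)$ followed by orthogonal projection, and let $\varsigma_0\ge\dots\ge\varsigma_{M-1}$ be its singular values. Passing to an orthonormal basis of $\mathcal P$ in both blocks of rows, we find
\[ |\Delta|=\Omega^2\,\varsigma_0\cdots\varsigma_{M-1}. \]
We estimate both factors with the following inequality, valid for $C>0$:
\begin{equation}\label{trap}
\sum_{0<k<m}2k\log\frac{eC}k\le m^2\Big(\log\frac Cm+\frac32\Big)+m\log\frac m{eC}.
\end{equation}
It is the trapezoid rule for a concave function.

\emph{The volume.} The monic Chebyshev polynomial of degree $k$ for $[0,pa]$ is bounded there by $2(pa/4)^k$, and $pa/4=M/(2\nu)$. So $\Omega\le\prod_{k<M}\sqrt{8M}\,(M/2\nu)^k/k!$. Using $k!\ge(k/e)^k$ and \eqref{trap}, we get
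\begin{equation}\label{vol}
2\log\Omega\le\big(1.5-\log(2\nu)+10^{-6}\big)M^2.
\end{equation}

\emph{The singular values.} With $r_k$ from Lemma \ref{approx}, write $e^\tau r_k(ts-\tau)=P(s)/Q(s)$, where $\deg P,\deg Q\le k$. By \eqref{par} and \eqref{ws},
\[ |w_s-P(s)/Q(s)|\le e^{2\tau}(\delta_k+e^{-4.79M}). \]
The products $Qu$ with $\deg u<M-k$ form a subspace of codimension $k$ in $\mathcal P$, which multiplication by $P/Q$ maps into $\mathcal P$. The min--max principle therefore gives
\[ \varsigma_k\le e^{2\tau}(\delta_k+e^{-4.79M}). \]
Let $m=2M/3$. This is an integer, $\tau/(8m)=3/320$, and
\[ -4.784M<\log\delta_m<-4.783M. \]
As $\log\delta_k$ is concave in $k$ and $\delta_0>1$, we have $\delta_k\ge\delta_m$ for $k\le m$. Hence $\varsigma_k\le2e^{2\tau}\delta_k$ for $k\le m$. For $k>m$ we use $\varsigma_k\le\varsigma_m$. With \eqref{trap}, this yields
\begin{align*}
\sum_{k<M}\log\varsigma_k&\le2\tau M+m\tau\log9+m^2\Big(\log\frac3{320}+\frac32\Big)+\frac M3\log\delta_m+4M\\
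&\le(0.1+0.0733-1.4087-1.5943)M^2+4M<-2.829M^2.
\end{align*}

Comparing with \eqref{dlow} and \eqref{vol}, we obtain $2.4\nu-\log(2\nu)>1.328$. But the left side is increasing on $[0.6,2/3]$ and is less than $1.313$ at $\nu=2/3$. This contradiction proves the proposition.
\end{proof}

\subsection{The second case for $p<2^{31}$}
The next statement also follows from (I) and \cite[Theorem 4]{Mi2}. We give a proof that does not depend on the upper bounds of \cite{Mi2}.

\begin{proposition}\label{small}
The second case is impossible for $17\le p<2^{31}$.
\end{proposition}

\begin{proof}
Suppose first that $X_0=0$. By (I) and Lemma \ref{kummer}, $|V_0|\le p^{i(p)}<\binom d{\lfloor d/2\rfloor}$. So there are distinct sets $J,J'\subset\{1,\dots,d\}$ of size $\lfloor d/2\rfloor$ such that, for
\[ \theta=\sum_{c\in J}(\sigma_c+\sigma_{-c})-\sum_{c\in J'}(\sigma_c+\sigma_{-c}), \]
the real number $\alpha_0^\theta=(1-\zeta/X)^\theta$ is a $p$-th power in $\K$. Its real $p$-th root $\gamma$ lies in $\K$, so it is totally real. Thus $\sigma\gamma=f_{\sigma\theta}(1/X)$ for every $\sigma$. These series are dominated by $(1-T)^{-1}$, whence $|\sigma\gamma-1|\le1/(H-1)\le1/Y$. On the other hand, $(\gamma)=\fA^\theta\ne(1)$ has a denominator of norm at most $Y^d$. Taking the norm of $\gamma-1$ gives $1\le Y^{d-2d}$, which is false.

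Now let $X_0=\pm1$. By (I) and Lemma \ref{kummer}, $V_0^-$ is trivial and $|V|\le p$. Since $4^d>dp^3$ for $d\ge8$, Proposition \ref{upper} applies with $k=g=3$ and $N=d+1$. Using $2p\le p^{5/4}$ and $8N\le p^2$, we get
\begin{equation}\label{smallup}
\log H\le(d+1)\Big(\frac{5d}{12}+\frac43\Big)\log p.
\end{equation}

For a lower bound we work in $\Q_p(\zeta)$, with the valuation normalized by $v(p)=1$. Put
\[ C=\frac{X_0+\zeta}{X_0-\zeta},\qquad z=\frac{X-X_0}{X+X_0},\qquad q=\frac{2z}p. \]
Then $\alpha_0/\bar\alpha_0=(1+zC)/(1-zC)$, and $v(q)\ge1$ by Lemma \ref{furt}. The number $C$ and the differences of its conjugates all have valuation $-X_0/(p-1)$. All $p$-th roots of $\alpha_0/\bar\alpha_0$ lie in $\K$. One of them is the sum of the $p$-adically convergent binomial series
\[ \gamma=\sum_{l\ge0}b_l\frac{(qC)^l}{l!},\qquad b_l\in1+p\Z_p. \]

Expand $C^j\gamma$, $0\le j<d$, in the basis $1,C,\dots,C^{p-2}$ over $\Q_p$, and let $d\le i\le p-2$. The basis elements have distinct valuations modulo $\Z$. So for $l\ge p-1$ the coefficient of $C^i$ in $C^l$ has valuation at least $-(l-i)/(p-1)$. For such $l$ we also have $v(l!)\le(l-p+2)/2\le(l-i)/2$. It follows that the coefficient of $C^i$ in $C^j\gamma$ lies in $q^{i-j}\big(1/(i-j)!+p\Z_p\big)$. Now
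\[ \det\big(1/(i-j)!\big)_{d\le i<2d,\ 0\le j<d}=\prod_{j<d}\frac{j!}{(d+j)!} \]
is a $p$-adic unit. Hence the determinant of these coefficients has valuation $d^2v(q)$.

Let $\Delta$ be the determinant of order $2d$ whose row indexed by $\sigma\in G$ consists of $\sigma(\zeta^j)$ and $\sigma(\zeta^j\gamma)$, $0\le j<d$. The numbers $\zeta^j$, $j<d$, span the same $\Z[1/2]$-module as the numbers $(X_0-\zeta)^{d-1}C^j$, $j<d$. Factoring out the norm of $(X_0-\zeta)^{d-1}$ and the Vandermonde determinant of the conjugates of $C$, we obtain
\[ v(\Delta)=\epsilon(d-1)-X_0\big(d-\tfrac12\big)+d^2v(q)\ge d^2-\tfrac12. \]
In particular $\Delta\ne0$. Since $(\gamma)=\fA/\bar\fA$ and $G$ permutes the rows, $(Y\Delta)^2$ is a rational integer. Thus $Y|\Delta|\ge p^{d^2-1/2}$. All entries have modulus $1$, so $|\Delta|<p^d$, and
\[ \log H>\log Y>\big(d^2-d-\tfrac12\big)\log p. \]
For $d\ge8$ this contradicts \eqref{smallup}.
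\end{proof}

\subsection{End of the proof}
In the first case, Lemma \ref{furt} and (II) give $p>10^{12}$. In the second case, Proposition \ref{small} gives $p>2^{31}$. In both cases, Corollary \ref{cupper} and Proposition \ref{lower} imply
\[ \frac1{31}<\frac2c\cdot\frac{\log^3p}{\sqrt p}. \]
The right side is decreasing in $p$ in this range. It is less than $0.011$ for $c=4$, $p=10^{12}$, and less than $0.029$ for $c=15$, $p=2^{31}$. Since $1/31>0.032$, both cases are impossible, and Theorem \ref{tdn} is proved. \qed

\section{Consequences for the binary Thue equation}

We now prove Theorem \ref{tbin}. A nontrivial solution of \eqref{bin} has $|X|\ge2$.

Suppose that an odd prime $p\mid n$ does not divide $\varphi^*(B)$. By Section \ref{link}, $X^{n/p}$ gives a solution of \eqref{dn}. By Theorem \ref{tdn} and (III), we have $p=3$ and $X^{n/3}\in\{18,-19,-2\}$. None of these numbers is a perfect power, so $n=3$. The corresponding values of $X^3-1$ are $17\cdot7^3$, $-20\cdot7^3$ and $-9$. They give exactly the two stated solutions.

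If there is no such odd prime, then $2\nmid\varphi^*(B)$. So $B$ is a power of $2$ and $\varphi^*(B)=1$. Then $n$ has no odd prime factor, and $4\mid n$. With $x=X^{n/4}$, the number $x^4-1$ is a square or twice a square. The former is impossible for $|x|\ge2$. In the latter case $x$ is odd, and the coprime integers $(x^2+1)/2$ and $x^2-1$ have a square product. Then $x^2-1$ is a square, which is again impossible. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{class}}
The estimate for $h^-$ is classical, and goes back to Lepist\"o and Mets\"ankyl\"a. We have
\[ h^-=2p\prod_{\chi\text{ odd}}\Big|\sum_{a=1}^d\chi(a)\Big(\frac ap-\frac12\Big)\Big|. \]
The mean square of the $d$ sums is $\sum_{a\le d}(a/p-1/2)^2\le p/24$. By the inequality of arithmetic and geometric means, $ph^-\le2p^2(p/24)^{d/2}\le(\sqrt p/4)^d$.

The real subfield $\K^+$ has degree $d\ge2^{30}$ and discriminant $p^{d-1}$. Let $R$ be its regulator and $\kappa$ the residue of its zeta function at $1$, so that
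\[ h^+R=\kappa(\sqrt p/2)^{d-1}. \]

\emph{The residue.} By Hecke's integral formula, the completed zeta function exceeds its polar term for $s>1$ \cite[Ch.~XVI, \S1]{Lg}. As $\pi^{-s/2}\Gamma(s/2)\le1$ for $1<s\le2$, this gives
\[ \kappa\le s(s-1)\,p^{d(s-1)/2}\,\zeta_{\K^+}(s). \]
Take $s=1+p^{-1/2}$. Each rational prime has at most $d$ prime ideals above it, and those not above $p$ have norm $\equiv\pm1\bmod p$. Therefore
\[ \log\zeta_{\K^+}(s)\le1+2d\sum_{j\ge1}(jp-1)^{-s}\le1+\sum_{j\ge1}j^{-s}\le2+\sqrt p. \]
Since $\log p/(2\sqrt p)<0.0003$, we conclude that $\kappa\le e^{0.001d}$.

\emph{The regulator.} We first count the integers $\beta\in\K^+$ whose conjugates are all bounded by $e^8$. Write $\beta=\sum_{i\bmod p}b_i\zeta^i$ with $b_i\in\Z$ and $|\sum b_i|\le p/2$; then $b_i=b_{-i}$. By Parseval's identity,
\[ p\sum b_i^2=\Big(\sum b_i\Big)^2+\sum_{\sigma\in G}|\sigma\beta|^2\le\frac p2\sum b_i^2+pe^{16}. \]
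So $\sum b_i^2\le2e^{16}$. Hence $|b_0|<4300$ and $\sum_{i=1}^d|b_i|\le e^{16}<d/100$. The number of such $\beta$ is therefore at most
\[ 10^4\cdot200^{d/100}\Big(\sum_{b\in\Z}200^{-|b|}\Big)^d\le10^4e^{0.063d}. \]

On the other hand, the first $d-1$ logarithmic coordinates of the units of $\K^+$ form a lattice of covolume $R$. Some translate of $[0,8)^{d-1}$ contains at least $8^{d-1}/R$ of its points. The last logarithmic coordinates of these units lie in an interval of length $8(d-1)$. So at least $8^{d-1}/(dR)$ of them have their last coordinate in a common interval of length $8$. Dividing these units by one of them, we obtain as many units with all conjugates bounded by $e^8$. Thus
\[ \frac{8^{d-1}}{dR}\le10^4e^{0.063d}. \]

Altogether, $ph^+\le10^4\,pd\,e^{0.064d}(\sqrt p/16)^{d-1}$. This is less than $(\sqrt p/15)^d$, because $\log(16/15)>0.0645$ and $d\ge2^{30}$. \qed

\subsection{Proof of Lemma \ref{approx}}
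If $\delta_k\ge1$, take $r_k=0$. This covers all $k\le\tau$, since $\log\delta_k$ is concave in $k$ and $(8/e)^2<9$. So let $\delta_k<1$ and $k>\tau$. The Pad\'e polynomial
\[ P(v)=\sum_{j=0}^k\binom kj\frac{(2k-j)!}{(2k)!}v^j \]
satisfies $vP''=(v+2k)P'-kP$, as well as Hermite's identity
\[ e^vP(-v)-P(v)=\frac{(-1)^kv^{2k+1}}{(2k)!}\int_0^1u^k(1-u)^ke^{uv}\,du. \]
Its zeros $v_1,\dots,v_k$ are nonzero, hence simple by the differential equation. If $v_1$ has least modulus, that equation gives $v_1+2k=2\sum_{j>1}v_1/(v_1-v_j)$. Each term of the sum has real part at most $1/2$, so $|v_1|>k$. For $|v|=\tau/2$ it follows that $|P(-v)|\ge(1-\tau/2k)^k\ge2^{-\tau}$. Hermite's identity then yields
\[ \Big|1-e^{-v}\frac{P(v)}{P(-v)}\Big|\le\frac\tau2\,(2\sqrt e)^\tau\Big(\frac{e\tau}{8k}\Big)^{2k}\le\frac{\delta_k}3. \]

Following Newman, write $z\in[-\tau,\tau]$ as $v+\bar v$ with $|v|=\tau/2$, and put
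\[ r_k(z)=\frac{P(v)P(\bar v)}{P(-v)P(-\bar v)}. \]
Numerator and denominator are symmetric in $v$ and $\bar v$, and $v\bar v$ is constant. So both are real polynomials in $z$ of degree at most $k$. Finally, $e^{-z}r_k(z)=|e^{-v}P(v)/P(-v)|^2$ differs from $1$ by at most $\frac23\delta_k+\frac19\delta_k^2\le\delta_k$. \qed

\end{document}
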